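\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cs}{2^\omega}
\newcommand{\uh}{{\upharpoonright}}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\DNC}{\mathrm{DNC}_2}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\Birth}{Birth}

\title{Logical Depth from Arbitrary Initial Conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study whether a noisy local dynamics can force logical depth, a question that goes back to Bennett. Bienvenu and Porter proved that no probabilistic algorithm produces a strongly deep sequence with positive probability. Our first main result is that there is nonetheless a one-dimensional, nearest-neighbor probabilistic cellular automaton, with positive rational transition probabilities, such that from every initial configuration, every limit distribution is concentrated on strongly deep configurations. All of its stationary measures have PA degree, which is optimal. Our second main result is that at time $t$, windows of polylogarithmic length already have depth $t^{\Omega(1)}$ with high probability. Both results persist under weak adversarial noise. They rest on a version of G\'acs's theorem on reliable computation that needs no initialization. We prove this version from scratch, and so also obtain a short new proof that the positive rates conjecture fails in discrete time.
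\end{abstract}

\maketitle

\section{Introduction}

Logical depth was proposed by Bennett \cite{Ben88} as a way to say precisely that a physical system has become organized. A string is deep if all of its nearly shortest descriptions take a long time to decode. An infinite sequence is strongly deep if, along its initial segments, the loss of compression caused by any computable time bound tends to infinity. The question behind these definitions was whether self-organization is a qualitative phenomenon of infinite systems, as a phase transition is: can the complexity of a homogeneous, locally interacting, noisy medium grow without bound in the limit of infinite space and time?

Bienvenu and Porter \cite{BP24} proved two theorems that bear on this question. The first is an obstacle: the strongly deep sequences form a negligible class. Hence a medium with a computable law and a computable initial state is almost surely not strongly deep at any finite time. The second is that every member of a deep $\Pi^0_1$ class is strongly deep. Such classes were introduced in \cite{BP16}, following work of Levin \cite{Lev13}. This means that depth can be guaranteed by a list of constraints, any violation of which is eventually detected.

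On the dynamical side, Toom \cite{Too80} showed that a noisy cellular automaton in two dimensions can remember a bit forever, and G\'acs and Reif \cite{GR88} used his rule to compute reliably in three dimensions. G\'acs \cite{Gac86,Gac01} achieved reliable computation in one dimension (see also \cite{Gra01}). He thereby refuted the positive rates conjecture, according to which every one-dimensional system with positive transition probabilities forgets its initial state. These automata can carry out long computations, and so can generate depth, provided that they are started correctly. In \cite{Gac01} the initial configuration can even be homogeneous. But these theorems do not say what happens from other initial configurations, and they do not describe all stationary states. Without noise, Hellouin de Menibus and Sablik \cite{HS} obtained noncomputable limit measures from suitable random initial configurations. Fat\`es, Marcovici, and Taati \cite{FMT} studied recovery from a damaged initial configuration and asked when it is possible under continuing noise. In the other direction, Marcovici, Sablik, and Taati \cite[Proposition 2.2]{MST} showed that if a computable probabilistic cellular automaton has only one stationary measure, then that measure is computable.

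In this article we show that depth can be unavoidable. We construct a one-dimensional medium such that, from every initial configuration and under any sufficiently weak noise, every limit distribution is concentrated on members of deep $\Pi^0_1$ classes (Theorem~\ref{thm-limit}). For a computable start and computable noise, the probability of strong depth is thus $0$ at every finite time and $1$ in every limit. This answers Bennett's question with no assumption on how the system is prepared. It also gives what is, to our knowledge, the first probabilistic cellular automaton with positive rational transition probabilities and no computable stationary measure. We further show that depth accumulates at a polynomial rate, uniformly in the initial configuration (Theorem~\ref{thm-finite}).

Both results come from a theorem on reliable computation without initialization (Theorem~\ref{thm-compute}). Its proof uses the idea, due to Kurdyumov and G\'acs, of a hierarchy in which colonies of cells simulate a more reliable system of the same kind. A large part of the difficulty in \cite{Gac86,Gac01} lies in repairing the colonies. Ours are never rebuilt and never compete for space. They are born at random positions, overlap freely, carry out one computation, and die at a fixed age. Whatever is left by the initial configuration or by a large fault expires in the same way. This is why no initialization is needed, and also why the proof is short. Unlike \cite{Gac01}, we treat only discrete time, and we make no attempt at efficiency.

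The article is organized as follows. Section~\ref{sec-background} contains the background on depth and on noisy media. In Section~\ref{sec-compute} we construct the medium and prove that it computes reliably. We prove the first main result in Section~\ref{sec-limit} and the second in Section~\ref{sec-finite}. In Section~\ref{sec-optimal} we show that no medium can force more than PA degree, and we derive the failure of the positive rates conjecture. One probability estimate is deferred to the appendix.

\section{Background}\label{sec-background}

\subsection{Complexity and depth}

We write $K(w)$ for the prefix-free complexity of $w$. For a number $s$, we write $K^{[s]}(w)$ for the least length of a program on which the universal prefix-free machine outputs $w$ within $s$ steps (or $\infty$ if there is none). Thus $K^{[s]}(w)-K(w)\geq d$ says that $w$ has depth at least $s$ at significance level~$d$. We use the coding theorem: if $\mu\geq 0$ is lower semicomputable and $\sum_w\mu(w)<\infty$, then $K(w)\leq-\log\mu(w)+O(1)$.

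A sequence $X\in\cs$ is \emph{strongly deep} if $K^{[s(n)]}(X\uh n)-K(X\uh n)\to\infty$ for every computable function $s$. It is \emph{order-deep} if there is one computable, nondecreasing, unbounded function that is eventually a lower bound for each of these differences.

For a finite alphabet $S$, we identify words over $S$ with binary strings through a fixed-length code. We identify a configuration in $S^{\Z}$ with the sequence that lists its symbols at $0,1,-1,2,-2,\dotsc$

\subsection{Deep $\Pi^0_1$ classes}

A $\Pi^0_1$ class is \emph{deep} if the universal continuous semimeasure of the set of length $n$ initial segments of its members tends to $0$ at a computable rate. Let $\DNC$ be the class of $X\in\cs$ such that $X(e)\neq\phi_e(e)$ for all $e$. An oracle has \emph{PA degree} if it computes a member of $\DNC$. A measure has PA degree if every oracle that computes its values on cylinders does.

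\begin{thm}[Bienvenu, Porter]\label{thm-bp}{\ }
\begin{itemize}
\item[(i)] $\DNC$ is a deep $\Pi^0_1$ class \cite{BP16} (see also \cite{Lev13}).
\item[(ii)] If $X$ belongs to a deep $\Pi^0_1$ class and $X\leq_{tt}Y$, then so does $Y$ \cite[Lemma 16]{BP24}.
\item[(iii)] Members of deep $\Pi^0_1$ classes are order-deep \cite[Theorem 9]{BP24}.
\item[(iv)] The oracles that compute a strongly deep sequence have Lebesgue measure $0$ \cite[Theorem 25]{BP24}.
\end{itemize}
\end{thm}

\subsection{Noisy media}\label{subsec-media}

A \emph{medium} consists of a finite set $S$ of states, a function $f\colon S^3\times\{0,1\}\to S$, and a rational $\gamma\in(0,1)$. At each step, each site of $\Z$ tosses a coin that shows $1$ with probability $\gamma$, and applies $f$ to its neighborhood and the coin.

To describe faults, we call $\xi\colon\Z^2\to\{0,1,*\}$ an \emph{environment}. A space-time diagram $\eta\colon\Z\times\omega\to S$ \emph{follows} $\xi$ if
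\[
\eta(x,t)=f\bigl(\eta(x-1,t-1),\eta(x,t-1),\eta(x+1,t-1),\xi(x,t)\bigr)
\]
whenever $t\geq1$ and $\xi(x,t)\neq *$. For diagrams on all of $\Z^2$ we drop the condition $t\geq1$. We write $\eta_t$ for the configuration at time $t$.

An \emph{$\varepsilon$-run} is a random diagram that follows a random environment whose entries are independent and equal $0$, $1$, $*$ with probabilities $(1-\varepsilon)(1-\gamma)$, $(1-\varepsilon)\gamma$, $\varepsilon$. Nothing is assumed about $\eta_0$ or about the states at the faults. They may be chosen by an adversary who knows the whole environment, including its future.

A nearest-neighbor \emph{probabilistic cellular automaton} (PCA) is a stochastic matrix $\theta$ from $S^3$ to $S$, applied independently at all sites. It has \emph{positive rates} if all entries of $\theta$ are positive. By compactness, every PCA has a shift-invariant stationary measure. A medium without faults is a PCA $\theta_f$. Let
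\[
\Theta_\varepsilon=\{(1-\varepsilon)\theta_f+\varepsilon\theta' : \theta'\text{ is a PCA with states }S\}.
\]
Every trajectory of a PCA in $\Theta_\varepsilon$ can be realized as an $\varepsilon$-run. For rational $\varepsilon>0$, the set $\Theta_\varepsilon$ contains a nonempty open set of PCAs with positive rates, and its rational points are dense in it.

\subsection{A universal partial function}

Every $p\in\omega$ can be written uniquely as $p=2^c(2e+1)-1$. Let $u(p)$ be the output of the $c$-th Turing machine on input $p$, provided that it halts with output $0$ or $1$. Note that the machine can read its own number $c$ from this input. A binary string $\sigma$ is \emph{$s$-correct} if $\sigma(p)=u(p)$ for every $p<|\sigma|$ such that $u(p)$ converges within $s$ steps.

\section{Reliable computation without initialization}\label{sec-compute}

In this section we prove the following theorem. Its point is that $n$ can stay fixed while $t$ grows, so that a small window reflects arbitrarily long computations.

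\begin{thm}\label{thm-compute}
There are a medium, rationals $\varepsilon,\alpha>0$, a number $n_0$, and a map $\Psi$ from words over $S$ to binary strings with the following properties. The string $\Psi(w)$ is computable in time $2^{|w|^{O(1)}}$ and has length at least $|w|^\alpha$ when $|w|\geq n_0$. For every $\varepsilon$-run $\eta$, all $t\geq n\geq n_0$, and every interval $I$ of $n$ sites,
\[
\Pr\bigl[\Psi(\eta_t\uh I)\text{ is $t^\alpha$-correct}\bigr]\geq 1-n^{-2}.
\]
\end{thm}

From a space-time diagram we will decode a chain of objects
\[
\eta\ \longmapsto\ (X_0,M_0)\ \longmapsto\ H_0\ \longmapsto\ (X_1,M_1)\ \longmapsto\ H_1\ \longmapsto\ \cdots,
\]
all of which live on the same lattice $\Z^2$. The pair $(X_k,M_k)$ obeys a rule $G_k$ outside a set of faults. This rule is an error-correcting version of a rule $F_k$, which $H_k$ obeys outside a much smaller set. The rule $F_k$ runs colonies, born at the points of $M_{k+1}$, and each colony computes one piece of $X_{k+1}$. Each colony also takes a string from the level above, corrects it against $u$ as far as it has time to, and shows it to the level below.

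Some ingredients are familiar. Besides the hierarchy of \cite{Gac86,Gac01}, we use von Neumann's majority voting \cite{vN56}, the principle from distributed consensus that one fault-free round restores agreement (see \cite{BG89}), and a program that is handed its own text, as in \cite{DRS12}. Hosting a virtual automaton on a changing set of hosts is similar in spirit to \cite{DGLLN}.

\subsection{Constants and scales}

Let $\kappa=2^{15}$ and $R=11\kappa$. Consider the graph with vertices $(h,i)$ for $h\in\Z$ and $1\leq i\leq13$, and with an edge from each vertex of \emph{layer} $h-1$ to each vertex of layer $h$. Draw $(h,i)$ at the point $(2^i,5h)$, and draw the edges as segments.

\begin{lem}\label{lem-drawing}
There is an integer $N>R$ with the following property. In the drawing magnified by $N$, for each sup-norm ball of radius $2R+2$ there are two vertices such that every edge meeting the ball is incident to one of them.
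\end{lem}

\begin{proof}
Suppose that three edges pass through a point that is not a vertex. Their lower ends have abscissas $2^{i_1}<2^{i_2}<2^{i_3}$, and their upper ends have abscissas $2^{j_1}>2^{j_2}>2^{j_3}$. By similar triangles,
\[
\frac{2^{i_3}-2^{i_2}}{2^{i_2}-2^{i_1}}=\frac{2^{j_2}-2^{j_3}}{2^{j_1}-2^{j_2}}.
\]
This is impossible, as the left side exceeds $1$ and the right side is less than $1$. So every point of the plane has a neighborhood with the required property. The drawing is vertically periodic and horizontally bounded, so by compactness all balls of some fixed positive radius have the property. Now magnify.
\end{proof}

Fix such an $N$, and let $D=45N$ and $\rho=2^{14}N$. We will choose integers $a<b$ and a multiple $A$ of $D$, in this order, each sufficiently large in terms of the previous ones. We choose $\varepsilon$ last. Until the medium has been fixed, $C$ and $O(\cdot)$ stand for constants independent of $k$, $a$, $b$, and $A$. For $k\in\omega$, set
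\[
A_k=A^{3^k},\qquad L_k=A_k^a,\qquad T_k=A_k^b,\qquad V_k=L_kT_k.
\]
Each of these numbers is cubed when $k$ increases by one. We use the notation
\[
[i,j]_k=(iL_k,jT_k),\qquad \|(x,t)\|_k=\max(|x|/L_k,\ |t|/T_k),
\]
and we write $B_k(z,r)$ for the closed $\|\cdot\|_k$-ball in $\Z^2$. A \emph{$k$-box} is a translate of $\square_k=[0,L_k)\times[0,T_k)\subseteq\Z^2$. Since $A$ is large, a distance $O(1)$ at level $k$ is less than $1$ at level $k+1$, and integers up to $V_{k+3}$ have fewer than $A_k$ digits. When $k$ is understood we write
\[
Q=L_k^2,\qquad U=T_k^2,\qquad W=\kappa Q,\qquad \Delta=[0,D]_k.
\]
Thus $[Q,U]_k=[1,1]_{k+1}$. Moreover $D$ divides $U$, and $U/D\geq W>D$.

\subsection{Colonies}

The colonies will run a one-tape Turing machine $\PP$, which we specify in Section~\ref{subsec-next}. We record its head and state on the tape, so that one step of $\PP$ is a radius-one map on tape symbols. This map fixes halted configurations and is defined arbitrarily on invalid ones.

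Fix $k$. The \emph{addresses} are the pairs $(i,j)$ of the following two kinds:
\begin{itemize}
\item $j=mD$, where $0\leq m\leq 2U/D$ and $|i|\leq\min(m,W)$;
\item $j=2U+mD+r$, where $1\leq m\leq 7U/D$, $0\leq r\leq\min(m,D-1)$, and $|i|\leq W$.
\end{itemize}
Those of the second kind are the \emph{display addresses}. They include all $(i,j)$ with $|i|\leq W$ and $2U+D^2\leq j\leq 9U$. The \emph{parent} of an address $(i,j)\neq(0,0)$ is the first of
\[
(i,j-D),\qquad (i-\sgn i,\ j-D),\qquad (i,j-D-1)
\]
that is an address. The parent always exists, and an address has at most four children. A display address has the same first coordinate as its parent.

A \emph{label} of level $k$ is either the symbol $\star$ or an address $(i,j)$ together with a word over the tape alphabet, its \emph{content}. The content is empty if $j<U$, has length $A_k^8$ if $U\leq j\leq 2U$, and has length $1+A_k$ if $j>2U$. In the last case, the final $A_k$ symbols are the \emph{message}, read as a binary string (any symbol other than $1$ counts as $0$).

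A \emph{history} $H$ assigns a set of labels $H(z)$ to each $z\in\Z^2$. A \emph{record} of $H$ is a point $z$ together with a label in $H(z)$. It is a \emph{star} if the label is $\star$ and a \emph{cell} otherwise. The \emph{origin} of a cell at $z$ with address $(i,j)$ is $z-[i,j]_k$, and the cells with a given origin form a \emph{colony}. Let
\[
\Birth(H)=\{z : \star\in H(z-\Delta)\text{ and $B_k(z-\Delta,1)$ contains at most $A_k^2$ stars}\}.
\]
A $k$-box lies within distance $1$ of each of its points, so for every $H$,
\begin{equation}\label{eq-birth}
\text{each $k$-box contains at most $A_k^2$ points of $\Birth(H)$.}
\end{equation}

We now define a history $F_k(H)$, which has no stars. If $B_k(z-\Delta,2)$ contains more than $A_k^7$ cells of $H$, we call $z$ \emph{crowded} and set $F_k(H)(z)=\varnothing$. Otherwise $F_k(H)(z)$ has one label with address $(0,0)$ if $z\in\Birth(H)$. It has one label with address $(i,j)\neq(0,0)$ if $H$ has a cell with origin $q=z-[i,j]_k$ whose address is the parent of $(i,j)$. It has no other labels. The contents are as follows.
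\begin{itemize}
\item If $j=U$, the content is a \emph{snapshot}. It gives $A_k$, $L_k$, $T_k$, and the transition table of $\PP$, and it lists the display cells of $H$ in the box $z-\Delta+\square_k$, with their positions relative to $q$. The list is omitted if it does not fit. For $i=\pm W$ we add an end marker, and for $i=-W$ also the head of $\PP$ in its initial state.
\item If $U<j\leq2U$, take the contents of the cells with origin $q$ and addresses $(i-1,j-D)$, $(i,j-D)$, $(i+1,j-D)$ as three consecutive blocks of tape. The new content is the middle block after one step of $\PP$.
\item If $j>2U$, the content is the first $1+A_k$ symbols of the content of the parent cell.
\end{itemize}
If a cell whose content is needed is absent or not unique, blanks are used instead. We say that $H$ \emph{obeys $F_k$ at $z$} if $H(z)\setminus\{\star\}=F_k(H)(z)$.

So an undisturbed colony spreads to full width, takes a snapshot of the older colonies around it, runs $\PP$ for $U/D$ steps, displays the result, and disappears.

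The map $F_k$ commutes with all translations of $\Z^2$, and $F_k(H)(z)$ depends only on $H\uh B_k(z-\Delta,2)$. If a $k$-box contains an uncrowded point $z$, then $B_k(z-\Delta,2)$ contains the parents of all cells of $F_k(H)$ in that box. Hence for every $H$,
\begin{equation}\label{eq-sparse}
\text{each $k$-box contains at most $4A_k^7+A_k^2$ records of $F_k(H)$.}
\end{equation}

\subsection{Error correction}

Divide each edge of the magnified drawing into $N$ equal steps. The vertices and the division points are the \emph{nodes}, where division points on different edges count as different nodes. Each node $v$ has a position $\pi(v)\in\Z^2$. A division point has one predecessor. A vertex of layer $h$ has thirteen predecessors $v_1,\dotsc,v_{13}$, where $v_i$ lies on the edge from $(h-1,i)$.

Shifting by nine layers translates the drawing by $(0,D)$. The finitely many orbits of nodes under this shift are the \emph{tracks}. The \emph{height} of a track is its number of steps, between $0$ and $9N-1$, above the last layer divisible by $9$.

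A \emph{physical history} $X$ of level $k$ consists of a level $k$ history $X^\tau$ for each track $\tau$. For a node $v$ in the track $\tau$, we write
\[
X_v(z)=X^\tau(z+[\pi(v)]_k).
\]
Given $X$ and a set $M\subseteq\Z^2$ of \emph{marks}, we define a physical history $G=G_k(X,M)$. If $v$ is a division point with predecessor $v'$, let $G_v(z)=X_{v'}(z)$. If $v$ is a vertex of layer $h$, let $Y_v(z)$ be the set of labels that lie in at least seven of the sets $X_{v_i}(z)$, and define $G_v(z)$ as follows.
\begin{itemize}
\item If $h\equiv0\pmod 9$, it is $F_k(Y_v)(z+\Delta)$, with $\star$ added if $z+[\pi(v)]_k-[0,5]_k\in M$.
\item If $h\equiv1\pmod 9$, it is $Y_v(z)\setminus\{\star\}$, with $\star$ added if $\star\in X_{v_i}(z)$ for each of $i=1,2,3$.
\item Otherwise it is $Y_v(z)$.
\end{itemize}
These conditions are invariant under the shift, so they define each $G^\tau$. The values $G^\tau(x,t)$ depend only on $X$ and $M$ at the points $(x',t')$ with
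\begin{equation}\label{eq-window}
|x-x'|\leq \tfrac{\kappa}{2}L_k\qquad\text{and}\qquad 3T_k\leq t-t'\leq 7T_k.
\end{equation}
It is important that this range does not involve $N$. We say that $(X,M)$ \emph{obeys $G_k$ at $z$} if $X^\tau(z)=G^\tau(z)$ for all $\tau$.

The history $H$ \emph{decoded from} $X$ is defined by letting $H(z)$ be the set of labels that lie in at least seven of the thirteen sets $X_{(-1,i)}(z)$. The same vote in layer $8$ gives $H(z+\Delta)$. For $i=1,2,3$, let $d_i=[2^iN,\,-2D-5]_k$.

\begin{lem}\label{lem-correct}
Suppose that $(X,M)$ obeys $G_k$ outside a set $E$. Let $H$ be decoded from $X$, and let $y\in\Z^2$.
\begin{itemize}
\item[(i)] If $E\cap B_k(y,\rho)$ does not contain four points at pairwise $\|\cdot\|_k$-distance greater than $2R$, then $H$ obeys $F_k$ at $y$.
\item[(ii)] If $E\cap B_k(y,\rho)=\varnothing$, then $X_{(-1,1)}(y)=H(y)$. In this case, moreover, $\star\in H(y-\Delta)$ if and only if $y+d_1$, $y+d_2$, and $y+d_3$ all lie in $M$.
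\end{itemize}
\end{lem}

\begin{proof}
Let $z$ be one of $y$, $y-\Delta$, $y-2\Delta$, and consider the nodes from layer $-8$ to layer $8$. For each such node $v$, the ball $B_k(z+[\pi(v)]_k,2)$ is contained in $B_k(y,\rho)$. Say that $v$ is \emph{hit} if this ball meets $E$. If $v$ is not hit, then $X_v=G_v$ on $B_k(z,2)$.

(i) Take $z=y-\Delta$. The set $E\cap B_k(y,\rho)$ is covered by three balls of radius $2R$. By Lemma~\ref{lem-drawing}, there is a set $J$ of at most six vertices such that every edge containing a hit node has an end in $J$. A hit vertex belongs to $J$, since it has more than six neighbors. Call the vertices outside $J$ \emph{good}. On $B_k(z,2)$, good vertices follow the rule, and edges between good vertices copy faithfully. Every layer has at least seven good vertices. So if the good vertices of a layer agree on whether a label is present at a point of $B_k(z,2)$, then the vote $Y_v$ gives that same answer at each good vertex $v$ of the next layer.

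One of the seven layers $-8,\dotsc,-2$ is disjoint from $J$. All good vertices of the following layer receive the same thirteen inputs, so they agree on $B_k(z,2)$. Layers $-7,\dotsc,-1$ only take votes, so the agreement persists to layer $-1$, where the common value must be $H$. Hence $Y_v=H$ on $B_k(z,2)$ for every good $v$ in layer $0$, and so $X_v(z)\setminus\{\star\}=F_k(H)(y)$. For labels other than $\star$, this agreement persists to layer $8$. Thus $H(y)\setminus\{\star\}=F_k(H)(y)$.

(ii) Now no node is hit. Taking $z=y$, we see that all vertices of layer $-1$ agree at $y$, which gives the first claim. Take $z=y-2\Delta$. Then $\star\in X_{(0,i)}(z)$ if and only if $y+d_i\in M$, for $i=1,2,3$. Layer $1$ takes the conjunction of these three conditions, and the later layers preserve it.
\end{proof}

\subsection{From one level to the next}\label{subsec-next}

A \emph{report} for a point $q$ is a list of the records of a physical history of level $k+1$ on the box $q+\square_{k+1}$, with at most $A_{k+1}^{8+3g}$ records on each track of height $g$. Positions are written relative to $q$. A report is coded by a word of length $A_k^{O(1)}$. For large $a$ we can pad this word with blanks to length $Q$.

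Given a level $k$ history $H_k$, we define the next level. Let $M_{k+1}=\Birth(H_k)$. The \emph{report of} $q\in M_{k+1}$ is the one coded by the first symbols of the cells with origin $q$ and addresses $(i,2U)$, $0\leq i<Q$. It is empty if these cells are not all present and unique, or if they do not code a report. The value of $X_{k+1}$ at $z$ is read from the report of the lexicographically least $q\in M_{k+1}$ such that $z\in q+\square_{k+1}$. It is empty if there is no such $q$.

Write $L=L_{k+1}$ and $T=T_{k+1}$, and set
\begin{align*}
Z_q&=q+\bigl[-\tfrac\kappa2L,\ (\tfrac\kappa2+1)L\bigr)\times[-7T,-2T),\\
O_q&=q+\bigl(-(\tfrac\kappa2+1)L,\ (\tfrac\kappa2+1)L\bigr)\times(-8T,-2T).
\end{align*}
By \eqref{eq-window}, the values of $G_{k+1}(X,M)$ on $q+\square_{k+1}$ depend only on $X$ and $M$ on $Z_q$. Also, $O_q$ contains every $q'$ such that $q'+\square_{k+1}$ meets $Z_q$. In particular, $Z_q\subseteq O_q$.

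We can now describe $\PP$. Its input is a row of $2W+1$ snapshots. It works in coordinates relative to their origin $q$, as follows.
\begin{enumerate}
\item It lists the origins of the display cells in its input that lie in $O_q$, keeping only the first $A_k^6$ if there are more. Call this set $M'$. For each $q'\in M'$ it assembles a report from the first symbols of the listed cells with origin $q'$ and first address coordinate $0\leq i<Q$, with the same default as above. Let $X'$ be obtained from $M'$ and these reports as $X_{k+1}$ was obtained above.
\item It computes $G_{k+1}(X',M')$ on $q+\square_{k+1}$. This is its own report.
\item It takes the first display cell of $X'$ on the track of $(-1,1)$ in the box $q-[0,5]_{k+1}+\square_{k+1}\subseteq Z_q$. It lets $\sigma$ be the first $A_k$ bits of the message of that cell, or $0^{A_k}$ if there is no such cell. For each $p<A_k$ such that $u(p)$ converges within $A_k$ steps, it resets $\sigma(p)$ to $u(p)$.
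\item At the start of block $i$ it writes the $i$-th symbol of its report (a blank if $i\notin[0,Q)$), followed by $\sigma$. It halts with its head at the right end of the tape.
\end{enumerate}

Step (2) always respects the size limits of a report. Indeed, $|M'|\leq A_k^6=A_{k+1}^2$. So by \eqref{eq-sparse}, a track of height $0$ receives at most $4A_{k+1}^7+2A_{k+1}^2\leq A_{k+1}^8$ records. A record on a track of height $g>0$ is a copy of a record on one of at most thirteen tracks of height $g-1$. Hence there are at most $13A_{k+1}^2A_{k+1}^{8+3(g-1)}\leq A_{k+1}^{8+3g}$ of these.

The definition of $\PP$ is not circular. The rule $G_{k+1}$ refers to $\PP$ only through its transition table, which $\PP$ treats as data read from its input. It likewise reads the parameters of level $k$ and cubes them. So a single machine serves for all $k$, $a$, $b$, and $A$.

Finally, we check that $\PP$ has enough space and time. Apart from the input, which is only scanned, all lists involved have size $A_k^{O(1)}$. The rule $G_{k+1}$ can be applied to such lists in polynomial time. This is because each output record comes from a mark, from a star, from a parent cell, or from a record that it copies, so the candidates can be listed and checked one at a time. Hence $\PP$ needs work space $A_k^{O(1)}$, which it keeps in a second component of its tape symbols, and time polynomial in the length of the tape. We choose $a$ so that the work space is at most $Q$. We then choose $b$ so that the running time, which is $Q^{O(1)}$, is at most $U/D$.

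\begin{lem}\label{lem-colony}
Suppose that $H_k$ obeys $F_k$ throughout $B_{k+1}(z,10\kappa)$, and that this ball contains at most $A_k^6$ points of $M_{k+1}$.
\begin{itemize}
\item[(i)] Every cell of $H_k$ in $B_{k+1}(z,8\kappa)$ has its origin in $M_{k+1}$.
\item[(ii)] Every $q\in M_{k+1}\cap B_{k+1}(z,5\kappa)$ is the origin of exactly one cell at each address. These cells carry a complete run of $\PP$ and display its report and its string $\sigma$.
\item[(iii)] If also $q\in B_{k+1}(z,2\kappa)$, then in this run $(X',M')$ agrees with $(X_{k+1},M_{k+1})$ on $Z_q$. In particular, the report of $q$ is the restriction of $G_{k+1}(X_{k+1},M_{k+1})$ to $q+\square_{k+1}$.
\end{itemize}
\end{lem}

\begin{proof}
A cell is within $\|\cdot\|_{k+1}$-distance $\kappa$ of its origin. So if a cell lies in $B_{k+1}(z,8\kappa)$, its whole colony lies in the region where $F_k$ is obeyed. The cell is then the only one with its origin and address. Following parents, we reach a cell with address $(0,0)$, so the origin is in $M_{k+1}$. This proves (i).

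For each $q$, the grid $\{q+[i,j]_k : i,j\in\Z\}$ has exactly one point in each $k$-box and at most $25$ points in each ball $B_k(y,2)$. Since $25A_k^6\leq A_k^7$, no point of $B_{k+1}(z,7\kappa)$ is crowded. Every snapshot taken in that ball fits, as it lists at most $A_k^6$ cells using $O(A_k)$ symbols for each. Now (ii) follows by induction along parents.

For (iii), note that the boxes in which $q$ takes its snapshots tile the strip
\[
q+[-WL_k,\ (W+1)L_k)\times[(U-D)T_k,\ (U-D+1)T_k).
\]
By (i), all display cells in this strip have their origins in $M_{k+1}$. Conversely, let $q'\in M_{k+1}\cap O_q$. Then (ii) applies to $q'$. Exactly one row $j$ of the grid of $q'$ meets the strip, and $3U-D<j\leq 9U$. The pairs $(i,j)$ with $0\leq i<Q$ are therefore display addresses, and their positions lie in the strip. So the whole report of $q'$ appears in the input. Thus $M'=M_{k+1}\cap O_q$, and the reports assembled in step (1) are the true ones. These data determine $X_{k+1}$ and $M_{k+1}$ on $Z_q$.
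\end{proof}

Note that the lemma makes no assumption on what the reports say. They may descend from an arbitrary initial configuration. What matters is that all nearby colonies read them in the same way.

\subsection{The medium and its faults}

The state of the medium at $(x,t)$ is a table, indexed in relative coordinates, with an entry for each point $(x',t')$ such that $|x-x'|\leq t-t'\leq 7T_0$. An entry consists of a bit and, for each track, a set of level $0$ labels. So the set $S$ of states is finite.

The function $f$ copies each entry with $t'<t$ from the previous state of the site $x+\sgn(x'-x)$. In the remaining entry, the site's \emph{own entry}, the bit is the coin. The label sets are computed by applying $G_0$ to the copied entries, taking as marks the points whose bit is $1$. The range \eqref{eq-window} lies inside the table, since $\kappa L_0\leq T_0$. We set $\gamma=A_0/V_0$.

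For a diagram $\eta$ on $\Z^2$, let $X_0$ be given by the label sets in the own entries, and let $M_0$ be the set of points whose own bit is $1$. Inductively, let $H_k$ be decoded from $X_k$, and obtain $(X_{k+1},M_{k+1})$ from $H_k$ as above. By induction, the values of $X_k$ and $M_k$ at $z$ are computed from $\eta\uh B_k(z,3)$.

Next we define a set $E_k$ of faults and two sets $M_k^-$ and $M_k^+$ of certain and possible marks. These depend only on the environment $\xi$, so the adversary has no influence on them. Let $M_0^-=\{z:\xi(z)=1\}$ and $M_0^+=\{z:\xi(z)\neq0\}$. Put $z$ in $E_0$ if $\xi$ takes the value $*$ in $B_0(z,\kappa)$, or if $B_0(z,1)$ contains more than $A_0^2$ points of $M_0^+$.

Given the sets of level $k$, let $\widehat E_k=\bigcup_{y\in E_k}B_k(y,2\rho)$ and
\begin{align*}
M_{k+1}^-&=\{y : y+d_1,\ y+d_2,\ y+d_3\in M_k^-\}\setminus\widehat E_k,\\
M_{k+1}^+&=\{y : y+d_1,\ y+d_2,\ y+d_3\in M_k^+\}\cup\widehat E_k.
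\end{align*}
Put $z$ in $E_{k+1}$ if one of the following holds for $B=B_{k+1}(z,10\kappa)$:
\begin{itemize}
\item[(a)] for some $y\in B$, the set $E_k\cap B_k(y,\rho)$ contains four points at pairwise $\|\cdot\|_k$-distance greater than $2R$;
\item[(b)] $M_{k+1}^+\cap B$ cannot be covered by $A_k^4$ many $k$-boxes;
\item[(c)] some $(k+1)$-box contained in $B$ is disjoint from $M_{k+1}^-$.
\end{itemize}
These definitions commute with translations. By induction, whether $z$ belongs to $E_k$, $M_k^-$, or $M_k^+$ depends only on $\xi\uh B_k(z,R)$.

\begin{prop}\label{prop-levels}
Let $\eta$ be a diagram on $\Z^2$ that follows $\xi$. For every $k$ we have $M_k^-\subseteq M_k\subseteq M_k^+$. If $z\notin E_k$, then $(X_k,M_k)$ obeys $G_k$ at $z$ and $|M_k\cap B_k(z,1)|\leq A_k^2$. If $z\notin E_{k+1}$, then the hypotheses of Lemma~\ref{lem-colony} hold at $z$.
\end{prop}

\begin{proof}
For $k=0$ the claims about marks are clear. Let $z\notin E_0$, and let $y$ lie in the range \eqref{eq-window} of $z$. The entry for $y$ in the state at $z$ was copied from the own entry at $y$ along a path in $B_0(z,\kappa)$, where there are no faults. So $G_0$ is obeyed at $z$.

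Assume the claims about $M_k$ and $E_k$, and let $y\notin\widehat E_k$. Lemma~\ref{lem-correct}(ii) applies at every $y'\in B_k(y,1)$. So each star of $H_k$ at such a point $y'-\Delta$ yields a mark $y'+d_1\in B_k(y+d_1,1)$. As $y+d_1\notin E_k$, there are at most $A_k^2$ of these. Hence $y\in M_{k+1}$ if and only if $\star\in H_k(y-\Delta)$, which holds if and only if all three points $y+d_i$ lie in $M_k$. It follows that $M_{k+1}^-\subseteq M_{k+1}\subseteq M_{k+1}^+$.

Now let $z\notin E_{k+1}$ and $B=B_{k+1}(z,10\kappa)$. Since (a) fails, $H_k$ obeys $F_k$ on $B$ by Lemma~\ref{lem-correct}(i). Since (b) fails, \eqref{eq-birth} gives $|M_{k+1}\cap B|\leq A_k^6=A_{k+1}^2$. So Lemma~\ref{lem-colony} applies. Since (c) fails, $z\in q+\square_{k+1}$ for some $q\in M_{k+1}$. Part (iii) of that lemma, for the least such $q$, shows that $G_{k+1}$ is obeyed at $z$.
\end{proof}

\begin{lem}\label{lem-prob}
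If $A$ is large enough and then $\varepsilon$ is small enough, the environment of an $\varepsilon$-run satisfies $\Pr[z\in E_k]\leq V_k^{-8}$ for all $k$ and $z$.
\end{lem}

The reason is that a new mark needs three old marks, so the density of marks is cubed along with the volume of a box, whereas (a) needs four old faults. The calculation is in the appendix. We now fix $A$ and a rational $\varepsilon>0$. From here on, except in the appendix, constants may depend on the medium.

\subsection{Passing messages down}

Say that $z$ is \emph{$j$-clear} if $B_j(z,3\rho)\cap E_j=\varnothing$.

\begin{lem}\label{lem-message}
Let $\eta$ be a diagram on $\Z^2$ that follows $\xi$, let $k\leq m$, and suppose that $z$ is $j$-clear for all $k<j\leq m+1$. Then every $k$-box inside $B_k(z,2\rho)$ contains a display cell of $H_k$, and all display cells of $H_k$ in this ball have $A_m$-correct messages.
\end{lem}

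\begin{proof}
We use downward induction on $k$. As $z\notin E_{k+1}$, Lemma~\ref{lem-colony} applies at $z$, and the box $z-[0,6]_{k+1}+\square_{k+1}$ contains a point of $M_{k+1}$. Each $k$-box inside $B_k(z,2\rho)$ meets the grid of this point at some $(i,j)$ with $|i|\leq 2Q$ and $4U\leq j\leq7U$. This is a display address, so the first claim follows from Lemma~\ref{lem-colony}(ii).

Any display cell in $B_k(z,2\rho)$ has an origin $q\in M_{k+1}\cap B_{k+1}(z,2\kappa)$, and its message is the string $\sigma$ that $q$ computed in step (3). If $k=m$, then $\sigma$ is $A_m$-correct by construction.

Suppose that $k<m$. By Lemma~\ref{lem-colony}(iii), step (3) inspects the true values of $(X_{k+1})_{(-1,1)}$ on the box
\[
q-[0,5]_{k+1}-[\pi(-1,1)]_{k+1}+\square_{k+1}\ \subseteq\ B_{k+1}(z,2\rho).
\]
Since $z$ is $(k+1)$-clear, Lemma~\ref{lem-correct}(ii) shows that these are the values of $H_{k+1}$. By the induction hypothesis, step (3) finds a display cell, and its message is $A_m$-correct. Truncating it and resetting bits to values of $u$ preserve this property.
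\end{proof}

It remains to read a message from the configuration at a single time. We do so by simulating its near future.

\begin{proof}[Proof of Theorem~\ref{thm-compute}]
Let $c_0=3\rho+R+1$ and $\alpha=1/(10b)$. For large $n$, let $k(n)$ be the greatest $k$ with $c_0T_{k+1}\leq n$. Then $n<c_0T_{k(n)+1}^3=c_0A_{k(n)}^{9b}$, so $A_{k(n)}\geq n^\alpha$ for large $n$.

Let $w$ be a word of large length $n$, and let $k=k(n)$. Place $w$ on an interval with middle site $x$ at some time $t$, and run the medium without faults for $3T_{k+1}$ steps. Let $z=(x,t+2T_{k+1})$. The word $w$ and at most $n^2$ coins determine the diagram on $B_{k+1}(z,1)$, and hence determine $H_k$ on $z+\square_k$. Let $\sigma$ be the message of the first display cell in this box, or $0^{A_k}$ if there is none. The distribution of $\sigma$ depends only on $w$. For $p<A_k$, let the $p$-th bit of $\Psi(w)$ be $1$ if and only if $\Pr[\sigma(p)=1]>1/2$. By trying all outcomes of the coins, we can compute $\Psi(w)$ in time $2^{n^{O(1)}}$. For short words, let $\Psi(w)$ be empty.

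Now let $\eta$ be an $\varepsilon$-run, let $t\geq n$, and let $w=\eta_t\uh I$. Keep $\eta$ up to time $t$, and continue it by applying $f$ everywhere with fresh independent coins. The result is again an $\varepsilon$-run. Its environment after time $t$ is obtained by replacing each fresh coin by $*$ independently with probability $\varepsilon$. Let $z$ and $\sigma$ be as above for this run, and let $m=k(t)\geq k$.

Extend the diagram arbitrarily to negative times. It then follows the environment obtained by changing all entries at times $\leq0$ to $*$. Since $t\geq c_0T_{m+1}$, this change does not affect whether $z$ is $j$-clear for $j\leq m+1$. So by Lemmas~\ref{lem-prob} and~\ref{lem-message}, the probability that $\sigma$ is not $A_m$-correct is at most
\[
\sum_{j>k}O(V_j)\,V_j^{-8}=O(T_{k+1}^{-7})=O(n^{-7/3}).
\]
This is at most $n^{-2}/2$ for large $n$. By Markov's inequality, with probability at least $1-n^{-2}$ the word $w$ is such that $\sigma$ is $A_m$-correct with conditional probability greater than $1/2$. For such $w$, the string $\Psi(w)$ is $A_m$-correct. As $A_m\geq t^\alpha$, the theorem follows.
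\end{proof}

\section{Limit states are deep}\label{sec-limit}

From now on, the medium, $\varepsilon$, $\alpha$, $n_0$, and $\Psi$ are those of Theorem~\ref{thm-compute}. A \emph{limit state} is a weak limit of the distributions of $\eta_{t_i}$, for some $\varepsilon$-run $\eta$ and some times $t_i\to\infty$. By compactness every run has a limit state. Every stationary measure of a PCA in $\Theta_\varepsilon$ is a limit state. We can now prove our first main result.

\begin{thm}\label{thm-limit}
Let $\nu$ be a limit state. Then $\nu$-almost every configuration is a member of a deep $\Pi^0_1$ class, and hence is order-deep and strongly deep. Moreover, $\nu$ has PA degree.
\end{thm}

\begin{proof}
For $p\in\omega$, let $n_p$ be the least $n\geq\max(n_0,p+2)$ with $n^\alpha>p$. For a configuration $\zeta$, let $\chi_p(\zeta)$ be the $p$-th bit of $\Psi(\zeta\uh[0,n_p))$. If $p\in\dom u$, then $u(p)$ converges within $t^\alpha$ steps for all large $t$. So Theorem~\ref{thm-compute} gives $\Pr[\chi_p(\eta_t)=u(p)]\geq1-n_p^{-2}$ for all large $t$. The event is clopen, so we can pass to the limit:
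\begin{equation}\label{eq-limit}
\nu\{\zeta:\chi_p(\zeta)=u(p)\}\geq1-(p+2)^{-2}\qquad\text{for all }p\in\dom u.
\end{equation}
By the Borel--Cantelli lemma, for $\nu$-almost every $\zeta$ the sequence $(\chi_p(\zeta))_{p\in\omega}$ differs in only finitely many places from an extension $Y\in\cs$ of $u$. Each $\chi_p$ reads a finite window that is computable from $p$, so $Y\leq_{tt}\zeta$.

Every extension $Y\in\cs$ of $u$ truth-table computes a member of $\DNC$. Indeed, from $e$ we can compute the number $c(e)$ of a machine that ignores its input, runs $\phi_e(e)$, and outputs a bit different from the result. Then $e\mapsto Y(2^{c(e)}-1)$ is in $\DNC$. The first claim now follows from Theorem~\ref{thm-bp}(i)--(iii).

Finally, by \eqref{eq-limit}, the number $\nu\{\chi_p=1\}$ is at least $3/4$ if $u(p)=1$ and at most $1/4$ if $u(p)=0$. Approximating it to within $1/8$ and rounding gives an extension of $u$. So $\nu$ has PA degree.
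\end{proof}

\begin{cor}\label{cor-pca}
There is a nonempty open set of one-dimensional nearest-neighbor PCAs with positive rates for which every stationary measure is noncomputable and is concentrated on strongly deep configurations.
\end{cor}

Take a rational PCA in $\Theta_\varepsilon$ and start it from any computable distribution. For each $t$, a probabilistic algorithm can produce $\eta_t$. So by Theorem~\ref{thm-bp}(iv), $\eta_t$ is strongly deep with probability $0$. In every limit state this probability is $1$. In this sense the appearance of depth is a qualitative transition at infinite time, of the kind Bennett asked about.

\section{Depth at finite times}\label{sec-finite}

Theorem~\ref{thm-limit} does not say how quickly depth appears. Our second main result gives a polynomial rate that holds for all runs at once. The proof adapts the diagonal argument behind the depth of the halting set \cite{Ben88} and of the completions of arithmetic \cite{Lev13}.

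\begin{thm}\label{thm-finite}
There are $\beta>0$ and $t_0$ such that the following holds for every $\varepsilon$-run $\eta$ and every $t\geq t_0$. If $I$ is an interval of $n$ sites, where $(\log\log t)^{1/\beta}\leq n\leq(\log t)^\beta$, then with probability at least $1-n^{-2}$ the word $w=\eta_t\uh I$ satisfies
\[
K^{[t^\beta]}(w)-K(w)\geq n^\beta.
\]
\end{thm}

\begin{proof}
Fix a polynomial-time coding of triples such that $\langle\ell,j,i\rangle=O(m^3)$ whenever $\ell,j,i<m$, and let $p(c,\ell,j,i)=2^c(2\langle\ell,j,i\rangle+1)-1$.

Consider the following machine. On input $p(c,\ell,j,i)$ it sets $m=\lfloor2^{\alpha\ell/4}\rfloor$ and $s=2^{2^j}$, and it proceeds only if $\ell,j,i<m$. For each word $w$ over $S$ with $2^\ell\leq|w|<2^{\ell+1}$, it computes
\[
\mu(w)=\begin{cases}2^{-K^{[s]}(w)}&\text{if }K^{[s]}(w)\leq|w|^2,\\ 0&\text{otherwise.}\end{cases}
\]
It also computes the string $y(w)\in\{0,1\}^m$ formed by the bits of $\Psi(w)$ at the positions $p(c,\ell,j,i')$, $i'<m$, reading $0$ at any position out of range. Since $\sum_w\mu(w)\leq1$, there is a first $y^*\in\{0,1\}^m$ such that
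\begin{equation}\label{eq-light}
\sum_{w\,:\,y(w)=y^*}\mu(w)\leq2^{-m}.
\end{equation}
The machine outputs $y^*(i)$. Note that $y^*$ does not depend on $i$. For some constant $C$, the running time is at most $2^{2^{C\ell}}s^C$ for all large $\ell$. From now on let $c$ be the number of this machine. Choose $\beta>0$ with $\beta<\alpha/4$ and $3C\beta<\alpha$.

Given large $t$ and $n$ as in the statement, let $\ell=\lfloor\log n\rfloor$, and let $j$ be least such that $s=2^{2^j}\geq t^\beta$. Then $s<t^{2\beta}$, $\ell<m$, and $j\leq\log\log t\leq n^\beta<m$. The positions $p(c,\ell,j,i)$ with $i<m$ are $O(m^3)$, so they are less than $n^\alpha$. On each of them the machine halts within $2^{(\log t)^{C\beta}}t^{2C\beta}\leq t^\alpha$ steps. By Theorem~\ref{thm-compute}, with probability at least $1-n^{-2}$ the word $w=\eta_t\uh I$ satisfies $y(w)=y^*$.

Suppose that it does. If $\mu(w)=0$, then $K^{[s]}(w)>n^2$ while $K(w)=O(n)$. Otherwise, consider the function equal to $2^m\mu$ on $\{w:y(w)=y^*\}$ and to $0$ elsewhere. It is computable uniformly in $(\ell,j)$, and its sum is at most $1$ by \eqref{eq-light}. Adding these functions with weights $(\ell+1)^{-2}(j+1)^{-2}$ and applying the coding theorem, we get
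\[
K(w)\leq K^{[s]}(w)-m+O(\log m).
\]
In both cases $K^{[s]}(w)-K(w)\geq n^\beta$ for large $t$. Since $s\geq t^\beta$, the theorem follows.
\end{proof}

\section{The set of stationary measures}\label{sec-optimal}

One might hope to strengthen Theorem~\ref{thm-limit} by forcing the configuration to encode one particular deep sequence, such as the halting set. The standard basis theorems show that this is impossible, and that PA degree is the most that can be forced. This explains why our proof passes through a deep class.

We use the following fact. The probability measures on $S^{\Z}$, viewed as lists of cylinder values, form an effectively compact space. For a computable PCA, the stationary measures form an effectively closed subset of this space, uniformly in the PCA.

\begin{prop}\label{prop-optimal}
Let $\theta$ be any PCA with computable transition probabilities.
\begin{itemize}
\item[(i)] Every oracle of PA degree computes a stationary measure of $\theta$.
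\item[(ii)] For every noncomputable $Z\in\cs$, there is a stationary measure of $\theta$ under which almost no configuration computes $Z$.
\end{itemize}
\end{prop}

\begin{proof}
Write cylinder values in signed binary notation. The names of the stationary measures then form a nonempty $\Pi^0_1$ class over a finite alphabet, which gives (i). By the cone avoidance theorem of Jockusch and Soare \cite{JS72}, some stationary measure $\nu$ has a name that does not compute $Z$. Suppose that $\nu\{\zeta:\Phi^\zeta=Z\}>0$ for a Turing functional $\Phi$. This set has conditional measure greater than $1/2$ in some cylinder. A majority vote in that cylinder computes $Z$ from any name of $\nu$, a contradiction.
\end{proof}

By \cite[Proposition 2.2]{MST}, a rational PCA as in Corollary~\ref{cor-pca} has more than one stationary measure. This already reproves G\'acs's theorem \cite{Gac86} that the positive rates conjecture fails in discrete time. We end by showing that the medium stores infinitely many bits, under every perturbation in $\Theta_\varepsilon$.

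\begin{cor}
Every PCA in $\Theta_\varepsilon$ has continuum many mutually singular shift-invariant stationary measures.
\end{cor}

\begin{proof}
Given $c$, let $p_i=2^c(2i+1)-1$. Say that $\nu$ \emph{stores} a finite or infinite binary sequence $y$ if $\nu\{\chi_{p_i}=y(i)\}\geq1-(p_i+2)^{-2}$ for all $i<|y|$.

Consider a machine that, on input $p_i$, reads $c$ and searches for a rational $\theta\in\Theta_\varepsilon$ and a string $y$ such that no shift-invariant stationary measure of $\theta$ stores $y$. By effective compactness this condition is c.e., and we let the search be independent of $i$. If the search succeeds and $i<|y|$, the machine outputs $y(i)$. Let $c$ be the number of this machine. If the search succeeded, then by \eqref{eq-limit} every stationary measure of $\theta$ would store $y$. As $\theta$ has a shift-invariant stationary measure, this is a contradiction.

So every string is stored by a shift-invariant stationary measure of every rational $\theta\in\Theta_\varepsilon$. Taking weak limits, we see that the same holds for every $Y\in\cs$ and every $\theta\in\Theta_\varepsilon$. If $\nu$ stores $Y$, then $\nu$-almost surely $\chi_{p_i}=Y(i)$ for all but finitely many $i$. Hence measures that store sequences differing in infinitely many places are mutually singular.
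\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem-prob}}

Here $C$ again denotes constants independent of $k$, $a$, $b$, and $A$. Let $\gamma_k=A_k/V_k$ and $r_k=4^{3^k}$. Then $\gamma_{k+1}=\gamma_k^3$ and, for large $A$, $r_{k+1}=r_k^3\leq A_k^{1/2}$. We prove by induction that
\begin{equation}\label{eq-induction}
\Pr[z\in E_k]\leq V_k^{-8},\qquad \Pr[z\in M_k^-]\geq\frac{2\gamma_k}{r_k},\qquad \Pr[z\in M_k^+]\leq\frac{r_k\gamma_k}{2}.
\end{equation}
We use two elementary facts. First, membership events of level $k$ at points with pairwise $\|\cdot\|_k$-distance greater than $2R$ are mutually independent. Second, if independent events have probabilities with sum $\mu$, then for an integer $r\geq 6\mu$ the probability that at least $r$ of them occur is at most $\mu^r/r!\leq2^{-r}$.

For $k=0$, the last two bounds hold for small $\varepsilon$, since $\gamma=\gamma_0$. The expected number of points of $M_0^+$ in $B_0(z,1)$ is then at most $18A$. So $\Pr[z\in E_0]\leq CV_0\varepsilon+2^{-A^2}$, which is at most $V_0^{-8}$ for large $A$ and small $\varepsilon$.

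Assume \eqref{eq-induction} for $k$. Then $\Pr[y\in\widehat E_k]\leq CV_k^{-7}\leq V_k^{-3}\leq\gamma_{k+1}/r_{k+1}$. The three points $y+d_i$ are at pairwise distance at least $2N>2R$. Hence
\begin{align*}
\Pr[y\in M_{k+1}^-]&\geq\frac{8\gamma_{k+1}}{r_{k+1}}-\frac{\gamma_{k+1}}{r_{k+1}}\geq\frac{2\gamma_{k+1}}{r_{k+1}},\\
\Pr[y\in M_{k+1}^+]&\leq\frac{r_{k+1}\gamma_{k+1}}{8}+\frac{\gamma_{k+1}}{r_{k+1}}\leq\frac{r_{k+1}\gamma_{k+1}}{2}.
\end{align*}
In particular,
\begin{equation}\label{eq-density}
V_{k+1}\Pr[y\in M_{k+1}^-]\geq A_k^{5/2}\qquad\text{and}\qquad V_{k+1}\Pr[y\in M_{k+1}^+]\leq A_k^{7/2}.
\end{equation}
It remains to bound the probabilities of the three conditions that define $E_{k+1}$.

For (a), there are at most $CV_{k+1}$ choices of $y$, and for each of them at most $CV_k^4$ choices of the four points. By independence, the probability of (a) is at most $CV_k^{3+4-32}=CV_k^{-25}$.

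For (b), cover $B$ by at most $CV_k^2$ many $k$-boxes from a grid. By \eqref{eq-density}, the expected number of them that meet $M_{k+1}^+$ is at most $CA_k^{7/2}$. Sort the boxes into $(2R+2)^2$ classes according to their grid coordinates modulo $2R+2$. Within a class, the events of meeting $M_{k+1}^+$ are mutually independent. If (b) holds, then at least $A_k^4/(2R+2)^2$ of these events occur in some class. For large $A$, the probability of (b) is therefore at most $C2^{-A_k^4/C}$.

For (c), note that by compactness every environment is followed by some diagram on $\Z^2$. So by Proposition~\ref{prop-levels} and \eqref{eq-birth}, a $k$-box never contains more than $A_k^2$ points of $M_{k+1}^-$. It follows that a given $k$-box meets $M_{k+1}^-$ with probability at least
\[
\frac{V_k\Pr[y\in M_{k+1}^-]}{A_k^2}\geq\frac{A_k^{1/2}}{V_k^2}.
\]
A $(k+1)$-box is the union of $V_k^2$ many $k$-boxes, at least $V_k^2/C$ of which lie in one class as above. So it is disjoint from $M_{k+1}^-$ with probability at most $\exp(-A_k^{1/2}/C)$. The probability of (c) is thus at most $CV_{k+1}\exp(-A_k^{1/2}/C)$.

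Since $V_k=A_k^{a+b}$ and $A_k\geq A$, the sum of the three bounds is at most $V_k^{-24}=V_{k+1}^{-8}$ for all $k$, once $A$ is large in terms of $a$ and $b$. This completes the induction. \qed

\end{document}
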